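# The operator product expansion converges at finite coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the operator product expansion (OPE) converges and is associative, non-perturbatively and at every real coupling, in the sine-Gordon model with $\beta^2<4\pi$ and in the critical Ising model in a magnetic field. The domain and exponential rate of convergence are those of a conformal theory. Both cases follow from a general state–field correspondence for ultraviolet-finite perturbations of two-dimensional conformal field theories (CFTs). We also solve the Holland–Hollands flow equation for these models at finite coupling.

## 1. Introduction

Hollands [1] proposed to define a quantum field theory by its OPE coefficients. The central axiom is associativity:

$$\mathcal C^B_{A_1\dots A_N}(x_1,\dots,x_N)=\sum_C \mathcal C^C_{A_1\dots A_M}(x_1,\dots,x_M)\,\mathcal C^B_{CA_{M+1}\dots A_N}(x_M,\dots,x_N).\tag{1}$$

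It should hold as a convergent sum whenever

$$\xi:=\frac{\max_{i\le M}|x_i-x_M|}{\min_{j>M}|x_j-x_M|}<1 .$$

**Previous results.**

- In CFT, convergence follows from the state–field correspondence [2,3].
- In $\varphi^4_4$ theory, Hollands and Kopper [4] proved convergence at each fixed order of perturbation theory. Holland and Hollands [5] proved (1) at each fixed order, using their flow equation [6]. They singled out a non-perturbative definition of quantum field theory as the main goal.
- Without conformal symmetry, the non-perturbative results for interacting theories are asymptotic. Bostelmann [7] derived an asymptotic OPE from a phase space assumption. Karrila, Virtanen and Webb [8] found the singular terms in the OPE of derivative fields in sine-Gordon for $\beta^2<4\pi$.
- Families of composite sine-Gordon fields were constructed in [9] and, for $\beta^2<6\pi$, in [10].
- The OPE of a perturbed CFT is widely used as a formal tool [11]. A paper of November 2026 summarizes its status: "In a theory with a mass scale, the state-operator correspondence is missing and, with it, any general statement about the convergence of the OPE" [12, footnote 3].

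**What is new.** We construct this missing correspondence (Theorem 1). We deduce convergence of the OPE, and (1) on the whole domain $\xi<1$, for all local fields (Theorem 2). This applies to infinite-volume correlation functions (Theorem 3). We solve the flow equation (Theorem 4) and verify our hypothesis in the two models (Theorem 5). To my knowledge these are the first interacting, non-conformal theories shown to have a convergent associative OPE. Neither small coupling nor integrability is used.

**Scope.** We treat two dimensions and perturbations of dimension $\Delta<1$, the range that needs no counterterms. This does not include $\varphi^4$ theories. Convergence of an OPE depends on the basis of composite fields. We construct bases in which it converges and make no claim about minimal subtraction.

**Method.** In radial quantization the perturbed Hamiltonian depends on the radius, so local fields are no longer eigenvectors. A frequency-function argument in the style of Agmon and Nirenberg [13] shows that a field of dimension $D$ still has energy at most $D+o(D)$ at every fixed radius. A functional annihilating all lower fields has energy at least $D-o(D)$. These facts play the role of the Bernstein–Walsh inequalities for polynomials [14]. As in that theory, orthogonalization then gives convergent expansions.

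## 2. Setting and results

Write $\mathbb D(x,r)$ for an open disc in $\mathbb R^2=\mathbb C$, and $\mathbb D_r=\mathbb D(0,r)$. Constants $c$ may change from line to line.

### The unperturbed theory

We use the following standard properties of a unitary, parity-invariant CFT.

**(C1)** The state space $V=\bigoplus_{E\ge0}V_E$ is an orthogonal sum of eigenspaces of the dilation generator $H$, with $V_0=\mathbb C\Omega$ and $\|\Omega\|=1$. Moreover $n(D):=\dim V_{\le D}=e^{o(D)}$. Each $V_E$ carries a unitary action of $O(2)$, with spins $|j|\le E$, and an antiunitary complex conjugation $\star$.

**(C2)** For $a_i\in V$ and distinct points $x_i$ there is a state $[a_1(x_1)\cdots a_N(x_N)]\in\prod_EV_E$. It is multilinear, symmetric, continuous in the points, and covariant under dilations, $O(2)$ and $\star$. We have $[a(0)]=a$, and the empty product is $\Omega$.

**(C3)** Suppose $x_1,\dots,x_M\in\mathbb D(x,r)$, with $M\geq0$, and the other points lie outside the closed disc. Then the first $M$ factors can be replaced by the convergent sum $\sum_E\psi_E(x)$, where $\psi=[a_1(x_1-x)\cdots a_M(x_M-x)]$.

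**(C4)** The correlation functions, which are the $\Omega$-components of these states, are Euclidean invariant and reflection positive. For a real scalar primary $\Phi$ and $|y|=1$, the map $a\mapsto[\Phi(y)a(0)]$ defines a Hermitian form on $V$.

See [3,15,16] for constructions of the free boson and Ising theories. Let $\mathcal H_r$ be the completion of $V$ in the norm $\|a\|_r=\|r^{-H}a\|$.

### The perturbation

Let $\Phi=\sum_\nu\Phi_\nu$ be a finite sum of real, $O(2)$-invariant primaries of dimensions $0<\Delta_\nu\le\Delta<1$.

A *perforated disc* is a set $\Sigma=\mathbb D_R\setminus\bigcup_{i=1}^N\overline{\mathbb D}(x_i,r_i)$, where $N\ge0$ and the closed discs are disjoint and lie in $\mathbb D_R$. For distinct $y_1,\dots,y_n\in\Sigma$ put

$$\rho_j=\min\Big(1,\ \operatorname{dist}(y_j,\partial\Sigma),\ \tfrac12\min_{k\ne j}|y_j-y_k|\Big).$$

Our one hypothesis concerns only the CFT.

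**Hypothesis (B).** There are constants $K$ and $K_\Sigma$ such that, for all $n\ge0$,

$$\Big\|\Big[\prod_{i=1}^Na_i(x_i)\prod_{j=1}^n\Phi_{\nu_j}(y_j)\Big]\Big\|_R\le K_\Sigma K^n\prod_i\|a_i\|_{r_i}\prod_j\rho_j^{-\Delta}.$$

Moreover $K_\Sigma\le K^{N+1}$ if $\Sigma$ is a concentric annulus, or if the discs $\mathbb D(x_i,2r_i)$ are disjoint and lie in $\mathbb D_{R/2}$.

The theory with interaction $g\int\Phi$ has the amplitudes

$$Z_\Sigma(a_1,\dots,a_N)=\sum_{n\ge0}\frac{(-g)^n}{n!}\int_{\Sigma^n}\Big[\prod_ia_i(x_i)\prod_j\Phi(y_j)\Big]\,dy.\tag{2}$$

Section 3 shows that these are bounded multilinear maps $\prod_i\mathcal H_{r_i}\to\mathcal H_R$ for every $g$, and that they compose under gluing. Let $Z_{r,R}$ be the amplitude of the annulus $r<|x|<R$.

**Definition.** A *local field of dimension at most $D$* is a family $O=(O_r)_{r>0}$ with $O_r\in\mathcal H_r$, such that $Z_{r,R}O_r=O_R$ and $r^D\|O_r\|_r$ stays bounded as $r\to0$. These fields form a space $\mathcal F_D$. Put $\mathcal F=\bigcup_D\mathcal F_D$ and $\mathcal F_{<D}=\bigcup_{0\le D'<D}\mathcal F_{D'}$, with $\mathcal F_{<0}=0$.

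Thus a local field is any insertion at a point with at most a power singularity. In Theorems 1–4 we assume (C1)–(C4) and (B). The coupling $g$ is any real number unless stated otherwise.

**Theorem 1 (state–field correspondence).**

(a) Each $Z_{r,R}$ is injective with dense range. Treating these maps as inclusions, we write $\mathcal A_r$ for $\mathcal H_r$ and put $\mathcal A=\bigcup_r\mathcal A_r$. Then $\mathcal F\subset\bigcap_r\mathcal A_r$.

(b) $\mathcal F_D\cong V_{\le D}$ as representations of $O(2)$.

(c) There are fields $O_A$ with dimensions $[A]$, and linear functionals $\ell^A$ on $\mathcal A$, such that $\{O_A:[A]\le D\}$ is a basis of $\mathcal F_D$ and $\ell^A(O_B)=\delta^A_B$. For all $L,\epsilon>0$ there is a constant $c$ such that, for all $A$ and $r\le L$,

$$\|O_A\|_r\le c\,e^{\epsilon[A]}r^{-[A]},\qquad \|\ell^A\|_r\le c\,e^{\epsilon[A]}r^{[A]}.\tag{3}$$

Here $\|\ell\|_r$ is the norm of $\ell$ on $\mathcal A_r$. Every $\psi\in\mathcal A_r$ satisfies

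$$\psi=\sum_A\ell^A(\psi)\,O_A,\tag{4}$$

with absolute convergence in $\mathcal A_R$ for every $R>r$.

Define products by $\psi_1(x_1)\cdots\psi_N(x_N):=Z_\Sigma(\psi_1,\dots,\psi_N)\in\mathcal A$. By gluing, this does not depend on the radii used. The OPE coefficients are

$$\mathcal C^B_{A_1\dots A_N}(x_1,\dots,x_N):=\ell^B\big(O_{A_1}(x_1-x_N)\cdots O_{A_N}(0)\big).\tag{5}$$

A *state* is a linear functional on $\mathcal A$ that is bounded on each $\mathcal A_r$. By (4), a state is determined by its one-point functions at a single point.

**Theorem 2 (convergence and associativity).** Let $x_1,\dots,x_N$ be distinct, $1\le M\le N$ and $\xi<1$. If $M=N$, put $\xi=0$.

(a) In every state $\omega$,

$$\omega\Big(\prod_{i=1}^NO_{A_i}(x_i)\Big)=\sum_C\mathcal C^C_{A_1\dots A_M}(x_1,\dots,x_M)\;\omega\Big(O_C(x_M)\prod_{j>M}O_{A_j}(x_j)\Big).$$

For every $\zeta>\xi$, the absolute values of the terms with $[C]\ge D$ sum to $O(\zeta^D)$.

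(b) Associativity (1) holds, with the same rate.

(c) The coefficients are real analytic at distinct points, translation invariant, and covariant under $O(2)$ and $\star$. They are symmetric in the first $N-1$ arguments and unchanged by inserting the identity field $\mathbf 1$ among these. Also

$$\mathcal C^B_{A_1\dots A_N}(\epsilon x_1,\dots,\epsilon x_N)=O\big(\epsilon^{[B]-\sum_i[A_i]}\big)\qquad(\epsilon\to0).$$

The base point is changed by $\mathcal C^B_{A_1\dots A_N\mathbf 1}(x,z)=\sum_C\mathcal C^C_{A_1\dots A_N}(x)\,\mathcal C^B_{C\mathbf 1}(x_N,z)$, which converges for all distinct points.

These are the two-dimensional versions of axioms C1–C7 in [5]. The base-point matrix $\mathcal C^B_{C\mathbf 1}$ is analytic but need not be polynomial, because the equations of motion hold in $\mathcal F$.

To define the vacuum, take a centred rectangle $\Lambda\supset\overline{\mathbb D}_r$ of width $w$ and height $h$. For $\psi\in\mathcal A_r$, let $\langle\psi\rangle_{w,h}$ be the $\Omega$-component of (2), with $\psi$ inserted at $0$ and the $y_j$ integrated over $\Lambda\setminus\overline{\mathbb D}_r$. Put $\omega_{w,h}=\langle\cdot\rangle_{w,h}/\langle\mathbf 1\rangle_{w,h}$. This is the usual finite-volume expectation.

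**Theorem 3 (infinite volume).** For each $r$ there is a constant $c_r$ with $\limsup_{w\to\infty}\|\omega_{w,h}\|_r\le c_r$ for all $h>5r$. Hence the limits $w\to\infty$ and then $h\to\infty$ exist along subsequences. Every such limit is a state, so Theorem 2 applies to its Schwinger functions.

The flow equation involves an infrared length, which we set to $1$. A *scheme* is a $g$-dependent basis $O_A$ adapted to the spaces $\mathcal F_D$, with dual functionals $\ell^A$ bounded on $\mathcal A_1$. It defines coefficients by (5) for $|x_i-x_N|<1$. An index $\Phi$ denotes the perturbing field. Let $\chi_i$ be the indicator of $|y-x_i|<1$, and consider

$$\begin{aligned}\partial_g\mathcal C^B_{A_1\dots A_N}={}&-\int dy\,\Big[\chi_N\,\mathcal C^B_{\Phi A_1\dots A_N}(y,x)-\sum_i\chi_i\sum_{[C]\le[A_i]}\mathcal C^C_{\Phi A_i}(y,x_i)\,\mathcal C^B_{A_1\dots C\dots A_N}\\&\qquad\qquad-\chi_N\sum_{[C]<[B]}\mathcal C^C_{A_1\dots A_N}\,\mathcal C^B_{\Phi C}(y,x_N)\Big]\\&+\sum_i\sum_C\kappa^C_{A_i}\,\mathcal C^B_{A_1\dots C\dots A_N}-\sum_C\mathcal C^C_{A_1\dots A_N}\,\kappa^B_C .\end{aligned}\tag{6}$$

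The first two lines are the Holland–Hollands equation, with the cutoff of each subtraction centred at its own point. (In [5] all cutoffs are centred at $x_N$.) The last line is an infinitesimal field redefinition, as in [5, §5.1]. Put

$$\Gamma_A^B=\int_{|y|<1}\mathcal C^B_{\Phi A}(y,0)\,dy\quad\text{if }[B]>[A],\qquad\Gamma_A^B=0\quad\text{otherwise}.$$

**Theorem 4 (flow equation).** Take the CFT coefficients as initial data at $g=0$.

(a) With $\kappa_A^C=\overline{\Gamma_C^A}$, equation (6) has a solution that is real analytic in $g$ on all of $\mathbb R$. It satisfies (1) whenever $\xi<1$ and $\max_i|x_i-x_N|<\frac12$.

(b) With $\kappa=0$, equation (6) has a solution in which each coefficient is meromorphic in $g\in\mathbb C$ and has a convergent Taylor series at $0$. Each equation holds for real $g$ outside a discrete set.

We do not claim that (1) converges in scheme (b).

**Theorem 5 (models).** Hypothesis (B) holds for:

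(a) the free boson with vertex operators $e^{ik\beta\varphi}$, $k\in\mathbb Z$, when $\Phi$ is a real combination of $\cos k\beta\varphi$ and $\sin k\beta\varphi$ with $0<k^2\beta^2<4\pi$;

(b) the Ising CFT, when $\Phi=\sigma$ is the spin field.

So Theorems 1–4 hold unconditionally for the sine-Gordon model [17], its multi-frequency versions, and the critical Ising model in a magnetic field [18].

## 3. The amplitudes

The next proof uses the nearest-neighbour method of Gunson and Panta [19].

**Lemma 6.** For $u>0$ and measurable $\Lambda\subset\Sigma$,

$$\sum_n\frac{u^n}{n!}\int_{\Lambda^n}\prod_j\rho_j^{-\Delta}\,dy\le\exp\Big(c\int_\Lambda\min(1,\operatorname{dist}(y,\partial\Sigma))^{-\Delta}dy\Big),$$

where $c$ depends only on $u$ and $\Delta$. The sum stays finite if one further point $y_0\in\Sigma$ is included and held fixed.

*Proof.* For $0<\delta\le1$ put
$$b(y)=\min(\delta,\operatorname{dist}(y,\partial\Sigma))^{-\Delta},\qquad f(y)=|y/2|^{-\Delta}\,1_{|y|<2\delta}.$$
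Since $\Delta<1$, we have $f\in L^1\cap L^2$. Choose $\delta$ so that $u\|f\|_1\le1/(2e)$.

If $y_{j'}$ is the nearest neighbour of $y_j$, then $\rho_j^{-\Delta}\le b(y_j)+f(y_j-y_{j'})$. Expand the product over $j$. Almost everywhere, the map $j\mapsto j'$ has only cycles of length two. So each term is a graph with edge weight $f$, and each component is one of two kinds:

- a rooted tree, with weight $b$ at the root;
- two rooted trees whose roots are joined by an edge of weight $f^2$.

Sum over all such graphs and integrate from the leaves. There are $k^{k-1}$ rooted trees on $k$ labelled vertices, and $\tau=\sum_{k\ge1}k^{k-1}u^k\|f\|_1^{k-1}/k!$ is finite. The exponential formula gives the bound $\exp(\tau\int_\Lambda b+\frac12\tau^2\|f\|_2^2|\Lambda|)$.

If $y_0$ is fixed, integrate its component towards $y_0$. With $k$ other vertices there are at most $(2k+1)(k+1)^{k-1}$ such components. The only new factor is $b(y_0)$ or $\sup_x\int_\Lambda f(x-y)b(y)\,dy$. The latter is finite because $\int_{\Lambda\cap\mathbb D(x,s)}b\le cs^{2-\Delta}$ for $s\le2$, and $2\Delta<2$. ∎

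This has four consequences.

**Convergence.** By (B) and Lemma 6, the series (2) converges absolutely. It defines a bounded multilinear map that is entire in $g$.

**Gluing.** Insert a perforated disc into a hole of another. For fixed $y_j$, the inner state lies in the Hilbert space of the hole and the outer map is bounded on that space, both by (B). By (C3), their composition is the integrand for the glued domain. Now integrate and use the binomial formula to distribute the $y_j$ between the two domains. It follows that the amplitudes compose.

**Scaling.** A dilation identifies $Z_{\epsilon\Sigma}$ isometrically with $Z_\Sigma$, with $\Phi_\nu$ replaced by $\epsilon^{2-\Delta_\nu}\Phi_\nu$. Hence
$$\sup_{0<\epsilon\le1}\|Z_{\epsilon\Sigma}\|<\infty.\tag{7}$$

**The fields $\mathbf 1$ and $\Phi$.** The amplitudes of discs without holes form a field $\mathbf 1\in\mathcal F_0$. It is nonzero because $\|\mathbf 1_r-\Omega\|_r\to0$, and inserting it fills a hole. The same series with a fixed insertion $\Phi(0)$ converges by Lemma 6. By scaling it defines a field $\Phi\in\mathcal F_\Delta$. Termwise differentiation and gluing give, for fixed $a_i\in\mathcal H_{r_i}$,

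$$\partial_gZ_\Sigma(a_1,\dots,a_N)=-\int_\Sigma\Phi(y)\,a_1(x_1)\cdots a_N(x_N)\,dy.\tag{8}$$

The integral of the norm of this integrand is at most $c\prod_i\|a_i\|_{r_i}$. The constant is uniform under $\Sigma\mapsto\epsilon\Sigma$ for $\epsilon\le1$.

## 4. The radial equation

Fix $\alpha\in(\Delta,1)$. Let $\mathcal H=\mathcal H_1$, and let $Q$ be the domain of $(1+H)^{1/2}$ with its natural norm. Define Hermitian forms on $V$ by $W_\nu a=\int_0^{2\pi}[\Phi_\nu(e^{i\theta})a(0)]\,d\theta$.

**Lemma 7.** The operator $(1+H)^{-\alpha/2}W_\nu(1+H)^{-\alpha/2}$ is bounded.

*Proof.* Let $0<a\le b\le1$ and $X=e^{-aH}W_\nu e^{-bH}$, which is bounded by (B). By (C3) and (C4), $X^*X$ is the conformal amplitude of the annulus $e^{-a-b}<|x|<e^{a+b}$ with two insertions, integrated over the circles of radii $e^{\pm a}$.

If the insertions are an angle $\theta\in[-\pi,\pi]$ apart, then $\rho_1,\rho_2\ge c\min(b,a+|\theta|)$. So (B) gives
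$$\|X\|^2\le c\int_{-\pi}^\pi\big(b^{-2\Delta}+a^{-\Delta}|\theta|^{-\Delta}\big)\,d\theta\le c\,(ab)^{-\Delta}.$$
Taking adjoints removes the restriction $a\le b$.

Let $\pi_j$ be the spectral projection of $1+H$ onto $[2^j,2^{j+1})$. Taking $a=2^{-j}$ and $b=2^{-k}$ gives $\|\pi_jW_\nu\pi_k\|\le c\,2^{(j+k)\Delta/2}$. Multiply by $2^{-(j+k)\alpha/2}$ and sum. ∎

Identify $\mathcal H_{e^t}$ with $\mathcal H$ by the unitary map $e^{-tH}$, and put
$$W(t)=g\sum_\nu e^{(2-\Delta_\nu)t}W_\nu .$$
After ordering the $y_j$ radially, $Z_{e^s,e^t}$ becomes the Dyson series

$$U(t,s)=\sum_n(-1)^n\int_{s<t_1<\dots<t_n<t}e^{-(t-t_n)H}W(t_n)\cdots W(t_1)e^{-(t_1-s)H}\,dt_1\cdots dt_n .$$

Let $t$ and $t-s$ be bounded above, and let $\tau_0,\dots,\tau_n$ be the successive time gaps. For $n\ge1$, Lemma 7 bounds the integrand, as a map $\mathcal H\to Q$, by
$$c^{n}\,\tau_0^{-\alpha/2}(\tau_1\cdots\tau_{n-1})^{-\alpha}\tau_n^{-(1+\alpha)/2}.$$
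Its integral is at most $c^{n}(t-s)^{n(1-\alpha)-1/2}/\Gamma(n(1-\alpha)+\frac12)$. After rescaling the simplex to unit size, the same estimate holds locally uniformly for complex $t,s$ with $\operatorname{Re}(t-s)>0$.

Therefore $U(t,s)$ is real analytic for $t>s$ as a map $\mathcal H\to Q$, and the same holds for $U(t,s)^*$. Also $U(t,t-1):\mathcal H\to Q$ is uniformly bounded for $t$ bounded above. The same estimate with target $\mathcal H$ shows that $U$ and $U^*$ tend strongly to $1$ as $t-s\to0$.

The Dyson series satisfies Duhamel's formula. So *forward solutions* $\psi(t)=U(t,s)\psi_0$ and *backward solutions* $\psi(t)=U(T,t)^*\psi_0$ satisfy, in the form sense,

$$\psi'=\mp(H+W(t))\psi.\tag{9}$$

The upper sign always refers to forward solutions. Where $\psi(t)\ne0$, write $\langle X\rangle=\langle\psi,X\psi\rangle/\|\psi\|^2$ and define the *frequency*
$$\mathcal N(t)=\langle H+W(t)\rangle,\qquad\text{so that}\qquad(\log\|\psi\|)'=\mp\mathcal N.$$

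**Lemma 8.** Fix $T$. There are constants $c_0\ge1$ and $c$, independent of the solution, such that for $t<T$ we have $\mathcal N+c_0\ge\frac12$ and

$$\pm\frac d{dt}(\mathcal N+c_0)^{1-\alpha}\le c\,e^t.\tag{10}$$

*Proof.* Lemma 7, Jensen's inequality and $2-\Delta_\nu>1$ give
$$|\langle W\rangle|+|\langle W'\rangle|\le c\,e^t\langle1+H\rangle^\alpha.\tag{11}$$
Since $\alpha<1$, we can choose $c_0$ so that $\langle1+H\rangle\le2(\mathcal N+c_0)$.

Both $\psi$ and $\psi'$ lie in $Q$, so we may pair (9) with either. This yields
$$\mathcal N'=\langle W'\rangle\mp2\,\frac{\|\psi'\|^2\|\psi\|^2-\langle\psi,\psi'\rangle^2}{\|\psi\|^4}.$$
By Cauchy–Schwarz, $\pm\mathcal N'\le|\langle W'\rangle|\le ce^t(\mathcal N+c_0)^\alpha$. ∎

By (10), $\mathcal N$ stays bounded above on bounded intervals in the direction of evolution. So a nonzero solution of either kind never reaches zero. Thus $U(t,s)$ and $U(t,s)^*$ are injective, which proves **Theorem 1(a)**.

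Next we construct the fields by the Lyapunov–Perron method. Let $\Pi_D$ be the orthogonal projection onto $V_{\le D}$, and let $D^+$ be the least eigenvalue of $H$ above $D$.

**Lemma 9.** Let $0\le D<\gamma<D^+$ and $G>0$. For all sufficiently negative $t_0$ and all complex $|g|<G$, the map $\psi\mapsto\Pi_D\psi(t_0)$ is an $O(2)$-equivariant bijection $\mathcal F_\gamma\to V_{\le D}$. Its inverse $v\mapsto\psi_v$ satisfies
$$\|\psi_v(t_0)-v\|\le c\,e^{t_0}\|v\|,\tag{12}$$
with $c$ independent of $t_0$. Moreover $\psi_v$ is holomorphic in $g$ for the norm $\sup_{t\le t_0}e^{\gamma(t-t_0)}\|\psi(t)\|_Q$.

*Proof.* In the Banach space of continuous $Q$-valued functions with this norm, consider the equation

$$\psi(t)=e^{-(t-t_0)H}v+\int_t^{t_0}e^{-(t-s)H}\Pi_DW(s)\psi(s)\,ds-\int_{-\infty}^te^{-(t-s)H}(1-\Pi_D)W(s)\psi(s)\,ds.$$

Put $\tau=t-s$ and take $t_0\le0$. By Lemma 7, the two weighted kernels are bounded by
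$$ce^{t_0}e^{(\gamma-D)\tau}\quad(\tau<0),\qquad ce^{t_0}\big(1+\tau^{-(1+\alpha)/2}\big)e^{-(D^+-\gamma)\tau}\quad(\tau>0).$$
Both are integrable, so the integral operator has norm $O(e^{t_0})$. For very negative $t_0$, a Neumann series gives a unique solution. It is holomorphic in $g$, equivariant, and satisfies (12).

This solution satisfies Duhamel's formula, and iterating that formula gives $\psi(t)=U(t,s)\psi(s)$. Extended to all $t$ by $U$, it lies in $\mathcal F_\gamma$.

Conversely, an element of $\mathcal F_\gamma$ lies in the Banach space, since $\|\psi(t)\|_Q\le c\|\psi(t-1)\|$. Apply Duhamel's formula to $\Pi_D\psi$ from time $t_0$, and to $(1-\Pi_D)\psi$ from a time $s\to-\infty$. The boundary term vanishes because $\gamma<D^+$. This gives the displayed equation. ∎

The next two inequalities are the main estimate of the paper.

**Proposition 10.** For each $L$ there is a constant $c_L$ with the following property. Put $\mathcal E_L(D)=\exp(c_L(1+D)^\alpha)$. For all $D\ge0$ and $r\le R\le L$,

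$$\|O\|_r\le\mathcal E_L(D)\,(R/r)^D\,\|O\|_R\qquad\text{if }O\in\mathcal F_D,\tag{13}$$

$$\|\ell\|_r\le\mathcal E_L(D)\,(r/R)^D\,\|\ell\|_R\qquad\text{if }\ell\in\mathcal A_R^*\text{ vanishes on }\mathcal F_{<D}.\tag{14}$$

*Proof.* By Lemma 9, the nested spaces $\mathcal F_\gamma$ with $D<\gamma<D^+$ have the same finite dimension, so they coincide. Let $\psi\ne0$ belong to them.

By (10), the limit $\mathcal N(-\infty)$ exists in $(-\infty,\infty]$. It is at most each such $\gamma$, because $(\log\|\psi\|)'=-\mathcal N$. Hence $\mathcal N(-\infty)\le D$. Integrating (10) from $-\infty$ gives
$$(\mathcal N(t)+c_0)^{1-\alpha}\le(D+c_0)^{1-\alpha}+ce^t.$$
So $\mathcal N(t)\le D+ce^t(1+D)^\alpha$ for $t\le\log L$, with $c$ independent of $D$. A second integration gives (13). It also shows that $\mathcal F_\gamma=\mathcal F_D$, which proves **Theorem 1(b)**.

Now let $\ell\ne0$ vanish on $\mathcal F_{<D}$. The vectors $\phi(t)$ representing $\ell$ on $\mathcal A_{e^t}$ form a backward solution, with $\|\phi(t)\|=\|\ell\|_{e^t}$.

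If $D>0$, apply Lemma 9 to the largest eigenvalue $D'<D$. Since $\phi(t_0)\perp\psi_v(t_0)$ for all $v\in V_{\le D'}$, (12) gives
$$\|\Pi_{D'}\phi(t_0)\|\le ce^{t_0}\|\phi(t_0)\|.$$
Thus $\liminf_{t\to-\infty}\langle H\rangle\ge D$. This also holds when $D=0$. By (11), $\mathcal N(-\infty)\ge D$.

Integrating (10) with the lower sign gives $(\mathcal N(t)+c_0)^{1-\alpha}\ge(D+c_0)^{1-\alpha}-ce^t$. Hence $\mathcal N(t)\ge D-ce^t(1+D)^\alpha$, again with $c$ independent of $D$. Integrating $(\log\|\phi\|)'=\mathcal N$ gives (14). ∎

The constants in Lemma 9 depend on spectral gaps of $H$, which may be very small. They are used only to identify $\mathcal N(-\infty)$, so they do not enter $c_L$.

Finally, **$\mathcal F$ is dense in every $\mathcal A_R$**. Indeed, if $\ell\in\mathcal A_R^*$ vanishes on $\mathcal F$, let $D\to\infty$ in (14). Then $\ell$ vanishes on the dense subspace $\mathcal A_{R/2}$.

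## 5. Proof of Theorem 1(c)

### A basis for bounded radii

Fix $L$. For each eigenvalue $D$ of $H$, choose an orthogonal basis $O_A$ of $\mathcal F_D\ominus\mathcal F_{<D}$ in $\mathcal A_L$. Set $[A]=D$ and normalize by $\|O_A\|_L=L^{-D}$. Put $\ell^A=L^{2D}\langle O_A,\cdot\rangle_L$. Proposition 10 gives

$$\|O_A\|_r\le\mathcal E_L([A])\,r^{-[A]},\qquad\|\ell^A\|_r\le\mathcal E_L([A])\,r^{[A]}\qquad(r\le L).\tag{15}$$

Since $n(D)=e^{o(D)}$, the series (4) converges absolutely as an operator $\mathcal A_r\to\mathcal A_R$ for $r<R\le L$. It agrees with the inclusion on the dense subspace $\mathcal F$, and hence everywhere.

### One basis for all radii

We now orthogonalize in a norm that combines all radii. Below, $D$ ranges over the spectrum of $H$, and $j,k$ are positive integers. Choose a nondecreasing integer function $m(D)\ge1$ that tends to infinity so slowly that
$$\Theta_D:=m(D)\,n(D)\,\mathcal E_{m(D)}(D)^2=e^{o(D)}.$$

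*Step 1: restrictions of states are dense in each $\mathcal A_m^*$.* The inclusion $\mathcal A_k\to\mathcal A_{k+1}$ is injective, so restriction $\mathcal A_{k+1}^*\to\mathcal A_k^*$ has dense range. Starting from $\ell_m\in\mathcal A_m^*$, choose $\ell_{k+1}\in\mathcal A_{k+1}^*$ with $\|\ell_{k+1}-\ell_k\|_j\le\epsilon2^{-k}$ for all $j\le k$. The limit is a state within $\epsilon$ of $\ell_m$ on $\mathcal A_m$.

*Step 2: projections.* For each $D$ there is a projection $P_D:\mathcal A\to\mathcal F_D$, bounded on every $\mathcal A_k$, such that

$$\|P_D\psi\|_j\le\frac{2\Theta_D}{m(D)}\max\big(1,(k/j)^D\big)\,\|\psi\|_k\qquad(j,k\le m(D)).\tag{16}$$

Indeed, by (15), the orthogonal projection in $\mathcal A_{m(D)}$ satisfies these finitely many inequalities without the factor $2$. Approximate its finitely many coefficient functionals by states. Then compose the resulting map with the inverse of its restriction to $\mathcal F_D$. A sufficiently close approximation gives (16).

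*Step 3: the norm.* Put $w_1=1$. For $k\ge2$, choose $w_k\in(0,1]$ so that
$$w_k\|P_D\psi\|_1\le2^{-k}\|\psi\|_k$$
for the finitely many $D$ with $m(D)<k$. Define
$$\|\psi\|_\infty^2=\inf\Big\{\sum_kw_k^{-2}\|\psi_k\|_k^2\ :\ \psi=\sum_k\psi_k\text{ is a finite sum with }\psi_k\in\mathcal A_k\Big\}.$$
This is a quotient of a pre-Hilbert norm, so it comes from a positive semidefinite inner product. It is invariant under $O(2)$ and $\star$, and $\|\psi\|_\infty\le w_k^{-1}\|\psi\|_k$.

Let $\mu_D=\max_{k\le m(D)}w_kk^D$, attained at $k=k(D)$. Then $k(D)\to\infty$, because for each $k$ we have $w_{k+1}(k+1)^D>w_kk^D$ when $D$ is large.

Let $\psi\in\mathcal F_D$ with $\|\psi\|_\infty<1$, and let $j\le m(D)$. Write $\psi=\sum_k\psi_k$ with $\|\psi_k\|_k\le w_k$, and apply $P_D$. In the norm $\|\cdot\|_j$, the terms $k\le m(D)$ contribute at most $2\Theta_D\max(1,\mu_Dj^{-D})$, by (16). The other terms contribute at most a constant depending only on $j$. Since $\mu_Dj^{-D}\ge w_j$, we obtain

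$$\|\psi\|_j\le c(j)\,\Theta_D\,\mu_D\,j^{-D}\,\|\psi\|_\infty\qquad(\psi\in\mathcal F_D,\ j\le m(D)).\tag{17}$$

In particular, $\|\cdot\|_\infty$ is a norm on $\mathcal F$.

*Step 4: the basis.* Choose an orthogonal basis $O_A$ of $\mathcal F_D\ominus\mathcal F_{<D}$ for this norm, consisting of fields of definite spin. Normalize by $\|O_A\|_\infty=\mu_D^{-1}$, and put $\ell^A=\mu_D^2\langle O_A,\cdot\rangle_\infty$. Each $\ell^A$ is a state.

Fix an integer $j\ge L$, and let $D=[A]$ be so large that $k(D)\ge j$. Then
$$\|O_A\|_j\le c(j)\,\Theta_D\,j^{-D},\qquad\|\ell^A\|_{k(D)}\le\mu_D/w_{k(D)}=k(D)^D.$$
Apply (13) to the first bound and (14) to the second, using $\mathcal E_{m(D)}(D)=e^{o(D)}$. This gives (3). For the finitely many remaining $A$, (3) follows directly from Proposition 10.

The expansion (4) now follows from (3) and density, as before. Finally, rescale the basis field of dimension zero, and its dual functional, so that this field is $\mathbf 1$. ∎

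## 6. Proof of Theorem 2

**(a)** Choose radii with
$$\max_{i\le M}|x_i-x_M|<r<R<\min_{j>M}|x_j-x_M|,$$
with no upper restriction if $M=N$. The ratio $r/R$ can be taken arbitrarily close to $\xi$.

The vector $\Psi=\prod_{i\le M}O_{A_i}(x_i-x_M)$ lies in $\mathcal A_r$. The functional
$$\psi\mapsto\omega\Big(\psi(x_M)\prod_{j>M}O_{A_j}(x_j)\Big)$$
is bounded on $\mathcal A_R$, because the holes around the $x_j$ can be taken arbitrarily small. Apply it to the expansion (4) of $\Psi$. By gluing, the result is the asserted identity.

By (3), the term $C$ is at most $c\,e^{2\epsilon[C]}(r/R)^{[C]}$. Together with $n(D)=e^{o(D)}$, this gives the rate.

**(b)** Put $T_z\psi=\psi(z)$. This map is bounded from $\mathcal A_r$ to $\mathcal A_R$ when $R>r+|z|$, and $T_zT_{z'}=T_{z+z'}$ by gluing. Apply (a) to the state $\ell^B\circ T_{-x_N}$.

**(c)** Symmetry and covariance follow from those of (2), because the spaces $\mathcal F_D\ominus\mathcal F_{<D}$ are invariant under $O(2)$ and $\star$. The identity property is gluing. The base-point formula is (a) with $M=N$ and $\omega=\ell^B\circ T_{-z}$. The scaling bound follows from (7) and (3).

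It remains to prove analyticity. Let $\mathsf R_\theta$ be rotation by $\theta$. By Theorem 1(b), the spin $j_A$ of $O_A$ satisfies $|j_A|\le[A]$. So the series
$$\mathsf R_\theta=\sum_Ae^{ij_A\theta}\,O_A\,\ell^A$$
converges as an operator $\mathcal A_r\to\mathcal A_R$ for $|\operatorname{Im}\theta|<\log(R/r)$. Thus rotations are analytic in $\theta$, at the cost of an arbitrarily small increase in radius.

Translations are products of rotations about different centres:
$$T_{(e^{i\theta}-1)b}=T_{-b}\,\mathsf R_\theta\,T_b\,\mathsf R_{-\theta}.$$
Compose two of these, with $b=\delta$ and $b=i\delta$, where $0<4\delta<R-r$. The map
$$(\theta_1,\theta_2)\mapsto\delta(e^{i\theta_1}-1)+i\delta(e^{i\theta_2}-1)$$
is a local analytic diffeomorphism at $0$. So $T_z:\mathcal A_r\to\mathcal A_R$ is real analytic near $z=0$.

Moving $x_i$ to $x_i+z_i$ replaces the argument $O_{A_i}$ of a fixed bounded multilinear map $Z_\Sigma$ by $T_{z_i}O_{A_i}$. Products of fields are therefore real analytic in their positions, and so are the coefficients. ∎

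## 7. Proof of Theorem 3

We use the multiple reflection method of constructive field theory [20]. Reflection positivity passes from (C4) to the integrated series by absolute convergence, and to insertions from $\mathcal H_r$ by continuity.

Let $Z(w,h)$ be the partition function of a $w\times h$ rectangle. It is continuous, $Z(0,h)=1$, and $|Z(w,h)|\le Ke^{cwh}$ by Lemma 6. Reflection positivity gives
$$Z(w,h)\ge0,\qquad Z\big(\tfrac{w+w'}2,h\big)^2\le Z(w,h)\,Z(w',h).$$
Taking $w'=0$ repeatedly shows that $Z>0$. So $\log Z$ is convex in $w$, and likewise in $h$.

It follows that $p(h)=\lim_{w\to\infty}w^{-1}\log Z(w,h)$ exists and is finite and convex, with $p(0)=0$. Convexity also gives, for $a>0$,

$$\lim_{w\to\infty}\frac{Z(w+a,h)}{Z(w,h)}=e^{ap(h)},\qquad p(h+a)-p(h)\ge p(a).\tag{18}$$

Take $a=5r$. Centre an $n\times m$ array of squares of side $a$ in a $(w+na)\times(h+ma)$ rectangle. Put a hole of radius $r$ at the centre of each square. Let $S_{n,m}$ be the supremum of the modulus of the unnormalized expectation, over all ways of filling the holes with unit vectors of $\mathcal H_r$.

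Use (B) with a very large outer radius, together with Lemma 6. This gives
$$S_{n,m}\le K^{nm+1}e^{c(w+na)(h+ma)},$$
with $c$ independent of $n,m,w,h$. Reflections preserve the norm of $\mathcal H_r$. So the Schwarz inequalities across the right edge and the top edge of the array give
$$S_{n,m}^2\le S_{2n,m}\,Z(w,h+ma),\qquad S_{n,m}^2\le S_{n,2m}\,Z(w+na,h).$$

Iterating the second inequality infinitely often gives
$$S_{n,1}\le Z(w+na,h)\,K^ne^{ca(w+na)}.$$
Iterating the first then gives
$$S_{1,1}\le Z(w,h+a)\,e^{ap(h)}Ke^{ca^2}.$$
Divide by $Z(w+a,h+a)$ and use (18):
$$\limsup_{w\to\infty}\|\omega_{w+a,h+a}\|_r\le Ke^{ca^2-ap(a)}.$$

By gluing, the functionals for different $r$ are compatible. Weak compactness and a diagonal argument finish the proof. ∎

## 8. Proof of Theorem 4

Fix a homogeneous orthonormal basis $a_A$ of $V$. The spaces $\mathcal H_r$ do not depend on $g$, and a dot denotes $\partial_g$ in these spaces. On each disc $|g|<G$, Lemma 9 provides a holomorphic frame $\psi_v$, which spans $\mathcal F_D$ for real $g$.

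**Scheme (a).** Let $p_D(g)$ be the orthogonal projection of $\mathcal H_1$ onto $\mathcal F_D\ominus\mathcal F_{<D}$. It is real analytic on $\mathbb R$, because the frame vectors are independent at radius $1$ by Theorem 1(a). For $[A]=D$, solve Kato's transport equation
$$\dot O_{A,1}=[\dot p_D,p_D]\,O_{A,1},\qquad O_{A,1}\big|_{g=0}=a_A.$$
This gives a real analytic orthonormal basis of $\mathcal H_1$, with $\langle O_{B,1},\dot O_{A,1}\rangle=0$ when $[A]=[B]$. Put $\ell^A=\langle O_{A,1},\cdot\rangle$.

This is a basis of the type (15) with $L=1$. The proof of Theorem 2(b) applies to it when $\max_i|x_i-x_N|<\frac12$, because all the discs used then fit inside $\mathbb D(x_N,1)$.

**Scheme (b).** Define $O_A$ in the span of the frame for $D=[A]$ by the condition $\Pi_DO_{A,1}=a_A$. The determinant of this finite linear system is holomorphic in $g$ and nonzero at $g=0$. So $O_A$ is meromorphic on $\mathbb C$ and regular at $0$.

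The matrix $\langle a_C,O_{A,1}\rangle$ is unitriangular. Hence there are dual functionals $\ell^B$ in the span of the $\langle a_C,\cdot\rangle$ with $[C]\le[B]$. They are meromorphic, and so are the coefficients (5). Each equation (6) with $\kappa=0$ involves finitely many basis fields, and we take $g$ real and away from their poles.

**The derivative of a field.** The rest of the proof covers both schemes. Fix $A$, and put
$$X(y)=\Phi(y)O_A(0),\qquad P=\sum_{[C]\le[A]}O_C\,\ell^C.$$
By Proposition 10, $P$ is bounded on $\mathcal A_r$ uniformly in $r\le1$. By (14) and duality, for $s\le r$ the distance in $\mathcal A_r$ from $\psi\in\mathcal A_s$ to $\mathcal F_{[A]}$ is at most $c(s/r)^{[A]}\|\psi\|_s$.

By (7), $\|X(y)\|_{2|y|}\le c|y|^{-\Delta-[A]}$. Combining these facts, and using the bound after (8) for the second estimate, we get
$$\|(1-P)X(y)\|_r\le c|y|^{-\Delta}r^{-[A]}\quad(|y|\le r/2),\qquad\int_{r/2<|y|<r}\|X(y)\|_r\,dy\le cr^{-[A]}.$$
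So for $r\le1$ we can define

$$k_A=\dot O_{A,r}+\int_{|y|<r}(1-P)X(y)\,dy-\int_{r<|y|<1}PX(y)\,dy\ \in\ \mathcal A_r.\tag{19}$$

By (8), $\dot O_{A,R}=\dot O_{A,r}-\int_{r<|y|<R}X(y)\,dy$ in $\mathcal A$. Hence $k_A$ does not depend on $r$.

Each term of (19) has $\mathcal A_r$-norm $O(r^{-\gamma})$ for every $\gamma>[A]$. For the first term this follows from the holomorphy in Lemma 9. For the second it follows from the estimates above. For the third, sum over dyadic annuli, using $\|\ell^C\|_s\|O_C\|_r\le c(s/r)^{[C]}$ and $[C]\le[A]$.

Therefore $k_A\in\mathcal F_{[A]}$, and we write $k_A=\sum_{[C]\le[A]}\kappa_A^CO_C$. Setting $r=1$ in (19) and differentiating $\ell^B(O_{A,1})=\delta_A^B$ gives

$$\ell^B(\dot O_{A,1})=\kappa_A^B-\Gamma_A^B,\qquad\dot\ell^B=\sum_C(\Gamma_C^B-\kappa_C^B)\,\ell^C.\tag{20}$$

The last sum is an orthonormal expansion in scheme (a) and a finite sum in scheme (b).

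In scheme (a), the matrix $\ell^B(\dot O_{A,1})$ is anti-Hermitian with vanishing diagonal blocks. So $\kappa_A^C=\overline{\Gamma_C^A}$. In scheme (b), $\Pi_{[A]}\dot O_{A,1}=0$, so $\kappa=0$.

**The flow equation.** Put $x_N=0$, and let $\Sigma$ be the unit disc with small holes of radius $r$ at the $x_i$. Differentiate
$$\mathcal C^B_{A_1\dots A_N}=\ell^B\big(Z_\Sigma(O_{A_1,r},\dots,O_{A_N,r})\big).$$

- By (8), the derivative of $Z_\Sigma$ gives the first integrand of (6) for $y\in\Sigma$.
- By (19), the derivative of $O_{A_i,r}$ gives that integrand for $|y-x_i|<r$, the $i$-th subtraction, and the term containing $\kappa_{A_i}$.
- By (20), the derivative of $\ell^B$ gives the last subtraction and the last term.

The sum is (6). The estimates above show that its integral converges absolutely. ∎

## 9. Proof of Theorem 5

### The free boson

We prove (B) for the boson with any discrete charge lattice $\mathbb L\subset\mathbb R^2$ whose elements $p=(p^+,p^-)$ satisfy $(p^+)^2-(p^-)^2\in2\mathbb Z$. The vertex state $e^p$ has dimension $|p|^2/2$. Part (a) is the case $\mathbb L=\mathbb Z\,(\beta,\beta)/\sqrt{4\pi}$.

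By linearity it suffices to treat insertions $e^{q_j}(y_j)$ with $|q_j|^2/2\le\Delta$. The argument extends Onsager's electrostatic inequality (see [19]) to coherent states. Boundedness of unperturbed multi-disc amplitudes is studied in [21].

*Step 1: coherent states.* Consider one chirality, with $[\mathsf a_m,\mathsf a_n]=m\delta_{m+n,0}$. For a finite sequence $\eta$ put
$$\varepsilon_r(\eta,p)=\exp\Big(\sum_{m\geq1}\eta_mr^m\mathsf a_{-m}/\sqrt m\Big)e^p,\qquad\|\varepsilon_r(\eta,p)\|_r=r^{-p^2/2}e^{|\eta|^2/2}.$$
Given disjoint discs $\mathbb D(x_i,r_i)\subset\mathbb D_R$, define functionals on holomorphic functions by
$$\mu_i(f)=p_if(x_i)+\sum_m\sqrt m\,\eta_{i,m}r_i^m\,f^{(m)}(x_i)/m!.$$

Let $F$ be the inner product in $\mathcal H_R$ of $\varepsilon_R(\bar\eta_0,p_0)$ with $[\prod_i\varepsilon_{r_i}(\eta_i,p_i)(x_i)]$, understood as the generating function of the matrix elements on $V$. It vanishes unless $p_0=\sum_{i\geq1}p_i$. In that case Wick's theorem gives, up to a constant phase,

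$$F=R^{-p_0^2}\exp\Big(\sum_{1\le i<k}(\mu_i\otimes\mu_k)\log(z-w)+\sum_{i\ge1}\sum_m\frac{\eta_{0,m}\,\mu_i(z^m)}{\sqrt m\,R^m}\Big).$$

Place the following real charge distributions on the circles $x_i+r_ie^{i\theta}$ and $Re^{i\theta}$:
$$\varsigma_i=\Big(p_i+2\operatorname{Re}\sum_m\sqrt m\,\eta_{i,m}e^{-im\theta}\Big)\frac{d\theta}{2\pi},\qquad\varsigma_0=-\Big(p_0+2\operatorname{Re}\sum_m\sqrt m\,\eta_{0,m}e^{im\theta}\Big)\frac{d\theta}{2\pi}.$$
Then $\mu_i(f)=\int f\,d\varsigma_i$ for $i\ge1$. Write $I(\varsigma,\varsigma')=\iint\log|z-w|\,d\varsigma\,d\varsigma'$. The Fourier series of the logarithm gives
$$\log|F|=\sum_{0\le i<k}I(\varsigma_i,\varsigma_k).$$
It also shows that the logarithm of the norm of the $i$-th coherent state is $-\frac12I(\varsigma_i,\varsigma_i)$.

So the matrix element between *normalized* coherent states has modulus $\exp(\frac12I(\varsigma,\varsigma))$, where $\varsigma=\sum_{i\geq0}\varsigma_i$. This is at most $1$, because a neutral charge distribution has $I(\varsigma,\varsigma)\le0$. The inequality holds for arbitrary real charges, and by continuity for tangent discs.

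*Step 2: a Gaussian bound.* Include both chiralities, and keep finitely many modes $m$. Let $G(\eta,p)$ be the logarithm of the modulus of the matrix element with normalized coherent states on the $N+1$ boundary circles of $\Sigma$ and insertions $e^{q_j}(y_j)$. Here $p=(p_1,\dots,p_N)\in\mathbb R^{2N}$, and $p_0$ is fixed by charge conservation.

Apply Step 1, treating each $y_j$ as a further disc of radius $\rho_j$. This gives
$$e^{G}\le\prod_j\rho_j^{-\Delta}.\tag{21}$$

The function $G$ is a real quadratic polynomial in $(\eta,p)$. Its homogeneous quadratic part $G_0$ is the same function without the insertions $y_j$.

Choose $\lambda>1$ so that the discs $\mathbb D(x_i,\lambda r_i)$ are disjoint and lie in $\mathbb D_{R/\lambda}$. Applying Step 1 to the same vectors with these radii gives
$$2G_0\le-\sum_{i\ge0}\sum_m(1-\lambda^{-2m})|\eta_{i,m}|^2-\log\lambda\sum_{i\ge1}|p_i|^2.$$
So $G$ attains its maximum, and $G-\max G$ is a translate of $G_0$.

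*Step 3: the norm.* In the Bargmann representation, the squared Hilbert–Schmidt norm of the amplitude restricted to the chosen modes is
$$\sum_{p\in\mathbb L^N}\int e^{2G}\prod\frac{d^2\eta}\pi\ \le\ \prod_j\rho_j^{-2\Delta}\ \prod_{m\ge1}(1-\lambda^{-2m})^{-2(N+1)}\ \Big(\sup_{s\in\mathbb R^2}\sum_{p\in\mathbb L}\lambda^{-|p-s|^2}\Big)^N.$$
The right side is finite and does not depend on the number of modes. This proves the inequality in (B) with $K_\Sigma\le c(\lambda)^{N+1}$. For well-separated discs, take $\lambda=2$.

*Step 4: concentric annuli.* Here we need a constant that is uniform as $r/R\to1$. Fix the incoming charge. Weyl unitaries on the incoming and outgoing Fock spaces translate $G$ in $\eta$, and preserve the quadratic part of $\log F$. Use them to move the maximum in $\eta$ to $0$.

The kernel then becomes a constant times $\exp(\sum_m(r/R)^m\eta_{0,m}\cdot\eta_{1,m})$, which is the kernel of a contraction. The constant is bounded by (21). Different incoming charges are mapped to orthogonal outgoing sectors. Hence $K_\Sigma=1$ works for annuli. This proves (a).

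### The Ising model

Write $V=V^+\oplus V^-$ for the decomposition under spin reversal. We use the standard bosonization of two independent Ising models ([22, §8.4]; see [16] for both theories as full vertex algebras), in the following form:

> The subtheory $(V^+\otimes V^+)\oplus(V^-\otimes V^-)$ embeds isometrically in the boson theory with $\mathbb L=\{(\frac m2+n,\frac m2-n):m,n\in\mathbb Z\}$. The embedding preserves $H$ and all products (C2). It sends $\sigma\otimes\sigma$ to $(e^q+e^{-q})/\sqrt2$, where $q=(\frac12,\frac12)$.

Let $b,a_1,\dots,a_N$ each lie in $V^+$ or $V^-$. Then
$$\Big\langle b,\Big[\prod_ia_i(x_i)\prod_j\sigma(y_j)\Big]\Big\rangle_R^2=\Big\langle b\otimes b,\Big[\prod_i(a_i\otimes a_i)(x_i)\prod_j(\sigma\otimes\sigma)(y_j)\Big]\Big\rangle_R.$$
By the bosonic bound, the right side has modulus at most
$$K_\Sigma K^n\,\|b\|_R^2\prod_i\|a_i\|_{r_i}^2\prod_j\rho_j^{-1/4}.$$
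Take square roots. Splitting general vectors into their two parity components costs a factor $2^{(N+1)/2}$. This proves (B) with $\Delta=\frac18$. ∎

## References

1. S. Hollands, *Quantum field theory in terms of consistency conditions I*, arXiv:0802.2198.
2. G. Mack, Commun. Math. Phys. 53 (1977) 155; D. Pappadopulo, S. Rychkov, J. Espin, R. Rattazzi, *OPE convergence in conformal field theory*, arXiv:1208.6449.
3. Y.-Z. Huang, L. Kong, *Full field algebras*, Commun. Math. Phys. 272 (2007) 345.
4. S. Hollands, C. Kopper, *The operator product expansion converges in perturbative field theory*, arXiv:1105.3375.
5. J. Holland, S. Hollands, *Associativity of the operator product expansion*, arXiv:1507.07730.
6. J. Holland, S. Hollands, *Recursive construction of operator product expansion coefficients*, Commun. Math. Phys. 336 (2015) 1555.
7. H. Bostelmann, *Operator product expansions as a consequence of phase space properties*, J. Math. Phys. 46 (2005) 082304.
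8. A. Karrila, T. Virtanen, C. Webb, *Operator product expansions of derivative fields in the sine-Gordon model*, arXiv:2503.21326.
9. M. B. Fröb, D. Cadamuro, *Local operators in the sine-Gordon model: $\partial_\mu\phi\,\partial_\nu\phi$ and the stress tensor*, arXiv:2205.09223.
10. M. Gubinelli, P. Paulovics, *Composite local observables of sine-Gordon via stochastic analysis*, arXiv:2611.14296.
11. Al. B. Zamolodchikov, Nucl. Phys. B 348 (1991) 619; R. Guida, N. Magnoli, Nucl. Phys. B 471 (1996) 361.
12. J. Albert, M. Forslund, A. Homrich, *The OPE of lines beyond CFT*, arXiv:2611.33272.
13. S. Agmon, L. Nirenberg, *Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space*, Comm. Pure Appl. Math. 20 (1967) 207.
14. J. L. Walsh, *Interpolation and Approximation by Rational Functions in the Complex Domain*, AMS, 1935.
15. M. S. Adamo, Y. Moriwaki, Y. Tanimoto, *Osterwalder–Schrader axioms for unitary full vertex operator algebras*, arXiv:2407.18222.
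16. Y. Moriwaki, *Code conformal field theory and framed algebra*, arXiv:2104.10094.
17. J. Fröhlich, Commun. Math. Phys. 47 (1976) 233.
18. F. Camia, C. Garban, C. M. Newman, *Planar Ising magnetization field II*, Ann. Inst. H. Poincaré Probab. Statist. 52 (2016) 146.
19. J. Gunson, L. S. Panta, Commun. Math. Phys. 52 (1977) 295; J. Junnila, E. Saksman, C. Webb, Ann. Appl. Probab. 30 (2020) 2099.
20. J. Glimm, A. Jaffe, *Quantum Physics: A Functional Integral Point of View*, 2nd ed., Springer, 1987; F. Guerra, L. Rosen, B. Simon, Commun. Math. Phys. 27 (1972) 10.
21. Y. Moriwaki, arXiv:2603.06491; A. G. Henriques, J. E. Tener, arXiv:2608.24437.
22. P. Ginsparg, *Applied conformal field theory*, arXiv:hep-th/9108028.
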